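\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}[theorem]{Main Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\OS}{\mathcal{O}_S}
\newcommand{\OSb}{\overline{\mathcal{O}}_S}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\quad}
\newcommand{\step}[1]{\medskip\noindent{\sl #1}\ }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{On integral points of bounded degree\\ on varieties with many units}
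\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that if a variety $U$ over a number field carries more than
$120n^2\dim U$ invertible regular functions which are multiplicatively independent
modulo constants, then its integral points of degree at most $n$ are not Zariski
dense. This extends the degeneracy theorems of Laurent and Vojta to points of bounded
degree. It applies in particular to the complement of any $120n^2k+2$ distinct
irreducible hypersurfaces of $\PP^k$, however they intersect.
\end{abstract}

\section{Introduction}

By a theorem of Laurent \cite{La}, the Zariski closure of a set of points of $\Gm^N$
whose coordinates are $S$-units of a fixed number field is a finite union of
translates of subtori. Hence, if a variety $U$ has more than $\dim U$ units which are
independent modulo constants, its integral points over a fixed number field are not
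Zariski dense. The same principle underlies Vojta's theorem
\cite[Theorem 2.4.1]{V1}, refined in \cite{V2}, on the complement of a divisor with
many components. For example, the integral points on the complement of $k+2$ distinct
irreducible hypersurfaces of $\PP^k$ are never dense. No condition is imposed on the
way in which the components meet.

Now let the points range over all extensions of degree at most $n$ of the ground
field. Their coordinates no longer lie in a group of finite rank, and the statements
above become false. For instance, each $S$-unit $u$ gives an integral point of degree
at most $2$ on $\PP^1\setminus\{0,1,\infty\}$, through the equation $x(1-x)=u$. The
problem treated here is whether the statements become true again when the number of
units, or of components, exceeds a bound depending only on $n$ and on the dimension.

For curves the answer is known. Corvaja and Zannier \cite{CZ2} studied quadratic
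integral points, and Levin \cite{L3} characterized the affine curves with infinitely
many integral points of degree at most $n$. Such a curve has at most $2n$ points at
infinity. In higher dimension, Levin formulated conjectures on integral points of
bounded degree in \cite{L1}. In \cite{L2} he proved a Subspace Theorem for such points,
for numerically proportional ample divisors in general position; see also Zhao
\cite{Zh}. Results of this type bound a sum of proximity functions by a multiple of
the height, and they cannot cover arbitrary configurations. Already for $q$ concurrent
lines in the plane, that sum reaches the trivial bound $(q-o(1))h$ on a dense set of
rational points. To the best of our knowledge, no bound independent of the position of
the components was known, even for quadratic points on complements of plane curves.

We solve the problem in every dimension and every degree, with a bound which is linear
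in the dimension. We first treat subvarieties of tori (Corollary \ref{cor:torus}) and
then arbitrary varieties (Main Theorem \ref{main}). As consequences we obtain Vojta's
theorem for points of bounded degree (Corollary \ref{cor:div}), a finiteness result
for plane curves through a common point (Corollary \ref{cor:plane}), and a degeneracy
criterion over a fixed number field which uses ramified covers
(Corollary \ref{cor:cover}). We do not determine the best dependence on $n$, and the
results are ineffective.

Everything is deduced from an inequality, Theorem \ref{tool}, which we prove by
applying the Subspace Theorem to symmetric Laurent polynomials in the conjugates of a
point. The general scheme, in which one chooses at each place a basis of small
functions in a fixed vector space, is that of Corvaja and Zannier \cite{CZ1,CZ2},
developed by Levin \cite{L1} and Autissier \cite{Au}. Symmetric products are used in
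\cite{CZ2,L2,L3}. In place of intersection theory at infinity we use a Euclidean norm
on the exponents, chosen as in Lewis's theorem on subspaces of $L_1$ \cite{Le}. For
this norm, a monomial which is as large as possible at a given place is, on average
over the places, almost orthogonal to most monomials of a basis. This yields the small
functions. Real directions of negligible height are handled through Ax's theorem
\cite{Ax} and lower bounds for the degree of monomial maps, an idea that comes from
Habegger's proof of the bounded height conjecture \cite{Ha}.

\section{Notation}

Throughout, $K$ is a number field, $\Kb\subset\C$ is its algebraic closure, and $S$ is
a finite set of places of $K$ containing the archimedean ones. We write $\OS$ for the
ring of $S$-integers and $\OSb$ for its integral closure in $\Kb$. The absolute value
$|\cdot|_v$ restricts on $\Q$ to the usual one raised to the power
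$[K_v:\Q_v]/[K:\Q]$. For each $v\in S$ we fix an extension of it to $\Kb$. The absolute
logarithmic height is denoted by $h$. The {\sl degree} of a point $P$ is $[K(P):K]$.

Varieties are defined over $\Kb$ and are irreducible over $\Kb$. Subvarieties of tori
are closed. For a variety $U$ we put
\[
u(U)=\rank\big(\Kb[U]^*/\Kb^*\big).
\]
A set $\Sigma\subset U(\Kb)$ is {\sl $S$-integral} if for each $f\in\Kb[U]$ there is a
non-zero integer $a$ with $af(\Sigma)\subset\OSb$. The $\OSb$-points of any model of
finite type form such a set. An {\sl $S$-unit point} of $\Gm^N$ is a point with all
coordinates in $\OSb^{\,*}$. Enlarging $K$ and $S$ preserves these properties and does
not increase degrees.

A sequence in $U(\Kb)$ is {\sl generic} if each proper closed subset of $U$ contains
only finitely many of its terms. As there are countably many closed subsets over $\Kb$,
a generic sequence can be chosen from any Zariski dense set.

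Let $V\subset\Gm^N$ be a subvariety. For $\lambda\in\Z^N$ we write
$x^\lambda=x_1^{\lambda_1}\cdots x_N^{\lambda_N}$. For $z\in\R^N$ we consider the
differential form
\[
\omega_z=z_1\frac{dx_1}{x_1}+\dots+z_N\frac{dx_N}{x_N}\ \in\ \Omega_{\C(V)/\C}.
\]
If $Z$ is a linear subspace of $\R^N$, then $\rk_VZ$ denotes the dimension over $\C(V)$
of the span of the $\omega_z$ with $z\in Z$. Thus $\rk_V\R^N=\dim V$.

\section{Statements}

Theorem \ref{tool} contains the Diophantine part of the paper. The space $Z$ in it will
consist of the real exponents that have negligible height along a generic sequence of
points. It need not be defined over $\Q$.

\begin{theorem}\label{tool}
Let $V\subset\Gm^N$ be a subvariety of positive dimension in which the $S$-unit points
of degree at most $n$ are Zariski dense. Then there is a linear subspace
$Z\subsetneq\R^N$ such that
\[
N-\dim Z\ \le\ 120\,n^2\,(\dim V-\rk_VZ).
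\]
\end{theorem}

An induction on the dimension removes $Z$ from the statement and gives a form of
Laurent's theorem for points of bounded degree.

\begin{corollary}\label{cor:torus}
Let $V\subset\Gm^N$ be a subvariety which is not contained in a translate of a proper
algebraic subgroup. If the $S$-unit points of degree at most $n$ are Zariski dense in
$V$, then $N\le120n^2\dim V$.
\end{corollary}

\head{Remark 1} Equivalently, take any set of $S$-unit points of degree at most $n$ in a
torus. Then each irreducible component $V$ of its Zariski closure lies in a translate
of a subtorus of dimension at most $120n^2\dim V$.

\medskip
The Main Theorem is the intrinsic form of this result.

\begin{maintheorem}\label{main}
Let $U$ be a variety defined over $K$, let $n\ge1$, and suppose that
\[
u(U)>120\,n^2\dim U .
\]
Then no $S$-integral set of points of degree at most $n$ is Zariski dense in $U$.
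\end{maintheorem}

\head{Remark 2} Let $\varphi:\PP^1\to\PP^1$ have degree $n$, with simple zeros and
poles, and put $U=\varphi^{-1}(\Gm)\times\Gm^{k-1}$. Then $u(U)=k+2n-2$. If $|S|\ge2$,
the points above $(\OS^*)^k$ form a dense $S$-integral set of points of degree at most
$n$. So the linear growth in $\dim U$ is best possible for fixed $n$, and any bound must
grow at least linearly in $n$. We do not claim that the factor $120n^2$ is optimal.

\head{Remark 3} For $n=1$ one may replace $u(U)$ by the logarithmic irregularity
\cite{V2}. For $n\ge2$ this is impossible: the affine curves $y^2=f(x)$ have arbitrarily
large genus and infinitely many integral points of degree at most $2$.

\medskip
The next statement extends Vojta's theorem. The divisors need not be ample, and nothing
is assumed about their singularities or their intersections.

\begin{corollary}\label{cor:div}
Let $X$ be a smooth projective variety of dimension $k$, and let $D_1,\dots,D_q$ be
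distinct prime divisors on $X$, all defined over $K$. Let $r$ be the rank of the subgroup
of ${\rm Pic}(X)$ generated by their classes. If $q>120n^2k+r$, then no $S$-integral set
of points of degree at most $n$ is Zariski dense in
$X\setminus(D_1\cup\dots\cup D_q)$. For $X=\PP^k$ it suffices that $q\ge120n^2k+2$.
\end{corollary}

Together with the known case of curves, this gives finiteness in situations where all
the divisors pass through one point.

\begin{corollary}\label{cor:plane}
Let $D_1,\dots,D_q\subset\PP^2$ be smooth curves of degree at least $2$, defined over
$K$. Suppose that they pass through a point $O$ with distinct tangents, and that no
three of them meet elsewhere. If $q\ge240n^2+2$, then every $S$-integral set of points
of degree at most $n$ on $\PP^2\setminus(D_1\cup\dots\cup D_q)$ is finite.
\end{corollary}

The last corollary concerns points over a fixed field. The Chevalley--Weil theorem
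allows one to use the units of an unramified cover. Here the cover may be ramified.

\begin{corollary}\label{cor:cover}
Let $\pi:U\to U_0$ be a finite surjective morphism of degree $n$ between affine
varieties, all defined over $K$. If $u(U)>120n^2\dim U_0$, then no $S$-integral subset
of $U_0(K)$ is Zariski dense.
\end{corollary}

\head{Remark 4} For example, let $V\subset\Gm^N$ be stable under $x\mapsto x^{-1}$ and
not contained in a translate of a proper algebraic subgroup, with $N>480\dim V>0$. Then
Corollary \ref{cor:cover} applies to the quotient of $V$ by this involution. If the
units of $V$ are the constant multiples of monomials, the quotient has no non-constant
unit at all.

\section{Auxiliary results}

We use the Subspace Theorem of Schmidt and Schlickewei in the following form; see
\cite[Chapter 7]{BG}.

\begin{theorem}\label{subspace}
For each $v\in S$ let $L_{v,1},\dots,L_{v,M}$ be linearly independent linear forms in
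$M$ variables with coefficients in $\Kb$, and let $\eps>0$. Then the non-zero vectors
$\mathbf x\in\OS^M$ satisfying
\[
\prod_{v\in S}\prod_{l=1}^M|L_{v,l}(\mathbf x)|_v<\exp(-\eps h(\mathbf x))
\]
lie in finitely many proper subspaces of $K^M$.
\end{theorem}

The following result is \cite[Corollary 14.14]{L1}; see also \cite[Theorem 1.3]{L3}. It
is needed only for Corollary \ref{cor:plane}.

\begin{theorem}\label{curves}
If the normalization of an affine curve has more than $2n$ points at infinity, then
every $S$-integral set of points of degree at most $n$ on the curve is finite.
\end{theorem}

The next two lemmas are versions of results of Lewis \cite{Le} and Ax \cite{Ax}. We
include the arguments, which are theirs, in the form that we need.

\begin{lemma}\label{lewis}
Let $E$ be a real vector space of dimension $s\ge1$. Let $(Q_v)$ be a finite family of
non-zero positive semidefinite quadratic forms on $E$ whose sum is positive definite.
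Then $E$ has a Euclidean norm for which, with $\rho_v=(\tr Q_v)^{1/2}$,
\[
\sum_v\frac{Q_v(z)}{\rho_v}=\|z\|^2\quad(z\in E),\qquad \sum_v\rho_v=s .
\]
\end{lemma}

\head{Proof.} Let $A_v$ be the matrix of $Q_v$ in some basis. The function
$B\mapsto\sum_v(\tr B^tA_vB)^{1/2}$ is a norm on $s\times s$ matrices, so it has a minimum
on the closed set $\det B=1$. After a change of basis the minimum is attained at $B=I$.
Put $\rho_v=(\tr A_v)^{1/2}>0$. Differentiation gives $\sum_v\rho_v^{-1}\tr(A_vX)=0$ for
every $X$ of trace zero. Hence $\sum_v\rho_v^{-1}A_v=cI$ with $c>0$. Dividing the basis
vectors by $c$, we obtain $c=1$. We declare this basis orthonormal. The second identity
follows from the first by taking traces.\qed

\begin{lemma}\label{ax}
Let $V\subset\Gm^N$ be a subvariety, $Z\subset\R^N$ a subspace, and $e=\rk_VZ$. There are
a subgroup $L\subset\Z^N$ and an integer $c$ with $0\le c\le e$ such that the functions
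$x^\lambda|_V$, $\lambda\in L$, generate a field of transcendence degree at most $c$ over
$\C$, and
\[
\dim Z\le\rank L+e-c .
\]
\end{lemma}

\head{Proof.} Put $F=\C(V)$ and $k=\dim V$. Let $\mathcal D$ be the space of
$\C$-derivations $\partial$ of $F$ such that $\omega_z(\partial)=0$ for all $z\in Z$. It
has dimension $k-e$ over $F$. The common kernel $C$ of these derivations is a field which
is algebraically closed in $F$. Let $c$ be its transcendence degree over $\C$, and put
$L=\{\lambda:x^\lambda\in C\}$. Then $\Z^N/L$ is torsion free. After a monomial change of
coordinates we may suppose that $L=\{0\}^m\times\Z^{N-m}$.

The projection of $Z$ to the first $m$ coordinates has dimension
$p\ge\dim Z-\rank L$. Choose $z_1,\dots,z_p\in Z$ with independent projections, and let
$\theta_j$ be the image of $\omega_{z_j}$ in $\Omega_{F/C}$. This space has dimension
$k-c$, and its dual contains $\mathcal D$. The annihilator of $\mathcal D$ therefore has
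dimension $e-c\ge0$, and it contains the $\theta_j$. It remains to prove that the
$\theta_j$ are independent over $F$.

Otherwise take a relation $\sum a_j\theta_j=0$ with as few terms as possible and with one
coefficient equal to $1$. For $\partial\in\mathcal D$, the Lie derivative of $\theta_j$
along $\partial$ is $d(\theta_j(\partial))=0$. Hence $\sum(\partial a_j)\theta_j=0$, and
minimality gives $a_j\in C$ for all $j$. So the forms $dx_l/x_l$, $l\le m$, satisfy a
non-trivial relation with coefficients in $C$. Expressing these coefficients in a
$\Z$-basis $\beta_1,\dots,\beta_t$ of the group they generate, we get
\[
\beta_1\frac{dy_1}{y_1}+\dots+\beta_t\frac{dy_t}{y_t}=0\quad\hbox{in }\Omega_{F/C},
\]
where the $y_j$ are non-trivial monomials in $x_1,\dots,x_m$. In particular $y_1$ is
transcendental over $C$. Choose a field $C_1$ between $C$ and $F$ such that $F/C_1$ is a
function field in one variable in which $y_1$ is non-constant. The relation persists in
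$\Omega_{F/C_1}$. Its residue at a zero of $y_1$ gives $\sum\beta_j\,{\rm ord}(y_j)=0$,
which contradicts the independence of the $\beta_j$ over $\Z$.\qed

\section{Proofs}

We first count independent monomials in a region which is elongated in the direction of
a real subspace. The degree estimate in the proof is of the kind used in \cite{Ha}.

\begin{lemma}\label{growth}
Let $Y\subset\Gm^m$ be a subvariety of dimension $d\ge1$, let $Z_0\subset\R^m$ be a
subspace, and put $e=\rk_YZ_0$. Fix any Euclidean norm on $\R^m$, and write
$\lambda=\lambda'+\lambda''$ with $\lambda'\perp Z_0$ and $\lambda''\in Z_0$. Let $H(r,R)$
be the dimension of the span of the functions $x^\lambda|_Y$ with $\lambda\in\Z^m$,
$\|\lambda'\|\le r$, $\|\lambda''\|\le R$. There are $c_1,c_2>0$ such that

\smallskip
{\rm(i)} $H(R,R)\le c_1R^d$ for all $R\ge1$;

{\rm(ii)} for each $B\ge1$ we have $H(r,Br)\ge c_2B^er^d$ for all sufficiently large $r$.

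\smallskip\noindent
The constant $c_2$ does not depend on $B$.
\end{lemma}

\head{Proof of Lemma \ref{growth}.} The dimension is the same over $\Kb$ and over $\C$.
After multiplication by one monomial, the functions in (i) become polynomials of degree
$O(R)$. So (i) follows from the Hilbert polynomial of the closure of $Y$ in $\PP^m$.

For (ii), choose $z_1,\dots,z_e\in Z_0$ and $z_{e+1},\dots,z_d\in\R^m$, all of norm at most
$1/(4d)$, such that $\omega_{z_1}\wedge\dots\wedge\omega_{z_d}$ is non-zero at some smooth
point $y_0\in Y(\C)$. For $w=(w_1,\dots,w_d)\in(\R^m)^d$ and $y$ near $y_0$ put
\[
\Phi_w(y)=\Big(\int_{y_0}^y\omega_{w_1},\dots,\int_{y_0}^y\omega_{w_d}\Big).
\]
By the inverse function theorem with parameters, there are $\eps,\eps_0>0$ such that,
whenever $\|w_j-z_j\|\le\eps_0$ for all $j$, the map $\Phi_w$ sends a neighbourhood of $y_0$
biholomorphically onto the open polydisc of radius $\eps$ about $0$. We may suppose that
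$\eps_0\le1/(4d)$. Fix $T$ so large that every point of $\R^m$ is within distance
$\eps_0T$ of $\Z^m$.

Given $B$, put $T_j=BT$ for $j\le e$ and $T_j=T$ for $j>e$. Choose $\mu_j\in\Z^m$ with
$\|\mu_j-T_jz_j\|\le\eps_0T$, and take $w_j=\mu_j/T_j$. Then
\begin{equation}\label{mu}
\|\mu_j'\|\le\frac T{2d},\qquad \|\mu_j''\|\le\frac{BT}{2d}.
\end{equation}
Consider $\varphi=(x^{\mu_1},\dots,x^{\mu_d}):Y\to\Gm^d$. Near $y_0$ its $j$-th component
is $y_0^{\mu_j}\exp(T_j\Phi_{w,j}(y))$. Hence $\varphi(y)=\varphi(y_0)$ whenever
$T_j\Phi_{w,j}(y)\in2\pi i\Z$ for all $j$. There are at least $\prod_j(\eps T_j/2\pi)$ such
points, and $\varphi$ is a local biholomorphism at each of them. All nearby fibres
therefore have at least as many points. Thus $\varphi$ is dominant, of degree
\[
\Delta\ge(\eps T/2\pi)^dB^e .
\]

The monomials span $\C(Y)$ over $\C(x^{\mu_1},\dots,x^{\mu_d})$, so we can choose a basis
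$x^{\nu_1},\dots,x^{\nu_\Delta}$. The monomials with exponents
\[
\nu_l+b_1\mu_1+\dots+b_d\mu_d\qquad(1\le l\le\Delta,\quad b_j\in\Z,\quad 0\le b_j\le r/T)
\]
are then linearly independent over $\C$ on $Y$. By (\ref{mu}), for large $r$ these exponents
satisfy $\|\lambda'\|\le r$ and $\|\lambda''\|\le Br$. Their number is at least
$\Delta(r/T)^d\ge(\eps/2\pi)^dB^er^d$.\qed

\head{Proof of Theorem \ref{tool}.} We enlarge $K$ so that $V$ is defined over $K$.

\step{Step 1: the conjugates and the space $Z$.}
Take a generic sequence $(P_i)$ of $S$-unit points of $V$ of degree at most $n$. We shall
pass to subsequences finitely many times. Since the assertion is stronger for smaller $n$,
we may suppose that each $P_i$ has degree exactly $n$. Let
\[
\bP_i=(P_{i,1},\dots,P_{i,n})\in V^n\subset(\Gm^N)^n
\]
be the list of its conjugates over $K$. Let $Y$ be minimal among the closed subsets of
$V^n$ containing infinitely many $\bP_i$. It is irreducible, and the terms lying in $Y$
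form a generic sequence of $Y$. We keep only these terms. Each of the $n$ projections
$Y\to V$ is dominant. Indeed, if the $P_{i,a}$ lay in a proper closed subset of $V$ for a
fixed $a$, then the $P_i$ would lie in the union of its finitely many conjugates.

Put $\Lambda=(\Z^N)^n$. The symmetric group $G$ on $n$ letters permutes the factors of
$\Lambda$ and of $(\Gm^N)^n$. We call a Laurent polynomial {\sl symmetric} if it is
$G$-invariant. A symmetric Laurent polynomial with integer coefficients takes values in
$\OS$ at the points $\bP_i$.

Let $h_i$ be the maximum of $\big|\log|\alpha|_v\big|$, for $v\in S$ and $\alpha$ a
coordinate of $\bP_i$. The coordinates of $P_i$ have height at most $|S|h_i$, so
$h_i\to\infty$ by Northcott's theorem. By compactness, we may suppose that there are
linear forms $\xi_{v,a}$ on $\R^N$, for $v\in S$ and $1\le a\le n$, not all zero, such that
\begin{equation}\label{limit}
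\lim_{i\to\infty}\frac{\log|\bP_i^\lambda|_v}{h_i}=\sum_{a=1}^n\xi_{v,a}(\lambda_a)
\qquad\hbox{for all }\lambda=(\lambda_1,\dots,\lambda_n)\in\Lambda .
\end{equation}
Let $Z\subsetneq\R^N$ be the intersection of their kernels, and put
\[
s=N-\dim Z\ge1,\qquad d=\dim Y,\qquad e=\rk_Y(Z^n),\qquad\delta=d-e .
\]
The space $\Omega_{\C(V)/\C}$ is spanned by the $\omega_z$, $z\in Z$, together with
$\dim V-\rk_VZ$ further forms. Pulling back by the $n$ dominant projections gives
$\delta\le n(\dim V-\rk_VZ)$. So it is enough to prove that $s\le120n\delta$. We assume
\begin{equation}\label{contra}
s>120\,n\,\delta
\end{equation}
and derive a contradiction.

\step{Step 2: a norm on the exponents.}
Let $S'$ be the set of $v\in S$ for which $\xi_v=(\xi_{v,1},\dots,\xi_{v,n})$ is non-zero.
Choose a complement $E$ of $Z$ in $\R^N$, and apply Lemma \ref{lewis} to the forms
$Q_v=\sum_a\xi_{v,a}^2$ on $E$, for $v\in S'$. Extend the resulting scalar product to $\R^N$
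so that $E\perp Z$, and give $(\R^N)^n$ the product structure, on which $G$ acts by
isometries. We write $\lambda=\lambda'+\lambda''$ with $\lambda'\in E^n$ and
$\lambda''\in Z^n$.

The scalar product identifies $\xi_v$ with a vector of $E^n$ of length $\rho_v$, and the
limit in (\ref{limit}) is $\langle\xi_v,\lambda\rangle$. For $v\in S'$ put
\[
w_v=\frac{\rho_v}s,\qquad \eta_v=\frac{\xi_v}{\rho_v},\qquad
m_v(\lambda)=\max_{g\in G}|\langle g\eta_v,\lambda\rangle| .
\]
Then $\sum_{v\in S'}w_v=1$, and $m_v$ is $G$-invariant. Put also
\[
\sigma=\sqrt{n/s},\qquad\gamma=\sqrt{1+92\sigma^2}.
\]
The Cauchy--Schwarz inequality gives
\[
\rho_v^2\,m_v(\lambda)^2\le n\sum_{a,b}\xi_{v,a}(\lambda_b)^2=n\sum_bQ_v(\lambda_b').
\]
Dividing by $s\rho_v$ and summing over $v$, we obtain from Lemma \ref{lewis}
\begin{equation}\label{moment}
\sum_{v\in S'}w_v\,m_v(\lambda)^2\le\sigma^2\|\lambda'\|^2 .
\end{equation}

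For a regular function $\psi$ on $Y$ and $v\in S'$ define
\[
\deg_v\psi=\limsup_{i\to\infty}\frac{\log|\psi(\bP_i)|_v}{\rho_vh_i}\ \in\ [-\infty,\infty).
\]
By (\ref{limit}), if $\psi$ is the restriction of a Laurent polynomial, then $\deg_v\psi$ is
at most the maximum of $m_v$ on its exponents.

\step{Step 3: a multiplier for each place.}
We claim that, after passing to a subsequence, there is $r_*>0$ with the following
property. For each $r\ge r_*$ and $v\in S'$ there is a symmetric Laurent polynomial $f_v$
such that
\begin{equation}\label{large}
\liminf_{i\to\infty}\frac{\log|f_v(\bP_i)|_v}{\rho_vh_i}\ge6.9\,\sigma r,
\end{equation}
and such that every exponent $\nu$ of $f_v$ satisfies
\begin{equation}\label{shift}
\begin{gathered}
\|\nu''\|\le(\gamma-1)r,\\
\|\lambda'+\nu'\|\le\gamma r\quad\hbox{whenever }\ \|\lambda'\|\le r\ \hbox{ and }\
m_v(\lambda)\le3\sigma r .
\end{gathered}
\end{equation}

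Fix $\eps\in(0,1/100]$ with $7\sigma\eps\le\gamma-\sqrt{1+91\sigma^2}$. Given $v\in S'$, choose
$\mu\in\Lambda$ and an integer $p\ge1$ with $\|\mu/p-\eta_v\|\le\eps$. Let
$F_1,\dots,F_{n!}$ be the elementary symmetric functions of the $n!$ monomials $x^{g\mu}$,
$g\in G$. The usual bound for the roots of a monic polynomial gives
$|\bP_i^\mu|_v\le2\max_j|F_j(\bP_i)|_v^{1/j}$. Along a subsequence there is thus a fixed $j$
with
\[
|F_j(\bP_i)|_v\ge2^{-j}|\bP_i^\mu|_v^{\,j}.
\]
These choices do not depend on $r$. Now put
\[
l=\lfloor7\sigma r/(jp)\rfloor,\qquad t=ljp,\qquad f_v=F_j^{\,l}.
\]
The left side of (\ref{large}) is at least
\[
lj\langle\eta_v,\mu\rangle\ge(1-\eps)t\ge0.99\,(7\sigma r-jp),
\]
so (\ref{large}) holds for large $r$.

An exponent $\nu$ of $f_v$ is a sum of $lj$ vectors of the form $g\mu$. Hence
$\|\nu-t\zeta\|\le\eps t\le7\sigma\eps r$ for some convex combination $\zeta\in E^n$ of the unit
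vectors $g\eta_v$. In particular $\|\nu''\|\le7\sigma\eps r\le(\gamma-1)r$. For $\lambda$ as in
(\ref{shift}) we have
\[
\|\lambda'+t\zeta\|^2\le r^2+2t\,m_v(\lambda)+t^2\le(1+42\sigma^2+49\sigma^2)r^2 .
\]
Therefore $\|\lambda'+\nu'\|\le(\sqrt{1+91\sigma^2}+7\sigma\eps)r\le\gamma r$, and the claim is
proved. From now on the sequence $(\bP_i)$ is fixed.

\step{Step 4: a scale of slow growth.}
For a parameter $R$ to be chosen, put
\[
\cA(r)=\{\lambda\in\Lambda:\ \|\lambda'\|\le r,\ \|\lambda''\|\le R+r\}.
\]
Let $W(r)$ be the $\Kb$-vector space of restrictions to $Y$ of the symmetric Laurent
polynomials with exponents in $\cA(r)$. We show that $R$ and $r\ge r_*$ can be chosen so that
\begin{equation}\label{slow}
0<\dim W(\gamma r)\le\tfrac32\dim W(r).
\end{equation}
Let $H$ be the function of Lemma \ref{growth} for $Y$ and $Z_0=Z^n$.

The $n!$ points $g\bP_1$ are distinct. By interpolation there are polynomials
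$b_1,\dots,b_{n!}$ such that $\det(b_l\circ g)_{l,g}$ does not vanish at $\bP_1\in Y$. To a
Laurent polynomial $F$ we associate the $n!$ symmetric Laurent polynomials
\[
\sum_{g\in G}(F\circ g)(b_l\circ g)\qquad(1\le l\le n!).
\]
If they all vanish on $Y$, then so does $F$, by Cramer's rule and the irreducibility of $Y$.
Suppose that $r$ is at least twice the norm of every exponent of the $b_l$. If the exponents
of $F$ satisfy $\|\lambda'\|\le r/2$ and $\|\lambda''\|\le R/2$, then those of the associated
polynomials lie in $\cA(r)$. It follows that
\[
n!\,\dim W(r)\ge H(r/2,R/2).
\]

Let $J\ge1$ be an integer, let $r_0\ge r_*$ be large in terms of $J$, and take
$R=\gamma^Jr_0$. Lemma \ref{growth} gives
\[
\dim W(r_0)\ge c_3\gamma^{Je}r_0^d,\qquad
\dim W(\gamma^Jr_0)\le H(2R,2R)\le c_4\gamma^{Jd}r_0^d,
\]
with $c_3,c_4>0$ independent of $J$ and $r_0$. The ratio of these dimensions is at most
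$(c_4/c_3)\gamma^{J\delta}$. By (\ref{contra}),
\[
\gamma^\delta\le\exp(46n\delta/s)<\exp(46/120)<3/2 .
\]
For large $J$ the ratio is thus smaller than $(3/2)^J$. Hence (\ref{slow}) holds for some
$r=\gamma^jr_0$ with $0\le j<J$. We fix these $R$ and $r$, and write $W=W(r)$ and $M=\dim W$.

\step{Step 5: a basis of $W$ for each place.}
The functions $\phi_\lambda=\sum_{g\in G}x^{g\lambda}|_Y$, for $\lambda\in\cA(r)$, span $W$.
Choose $\cB\subset\cA(r)$ such that $(\phi_\lambda)_{\lambda\in\cB}$ is a basis. We have
$\deg_v\phi_\lambda\le m_v(\lambda)$ for $v\in S'$.

For $v\in S'$, let $W_v$ be the span of the $\phi_\lambda$ with $\lambda\in\cB$ and
$m_v(\lambda)\le3\sigma r$. Write $\dim W_v=(1-\beta_v)M$. From (\ref{moment}), by the
inequalities of Chebyshev and of Cauchy--Schwarz,
\begin{equation}\label{average}
\sum_{v\in S'}w_v\beta_v\le\frac19,\qquad
\sum_{v\in S'}w_v\sum_{\lambda\in\cB}m_v(\lambda)\le\sigma rM .
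\end{equation}

By (\ref{shift}), both $W_v$ and $f_vW_v$ are contained in $W(\gamma r)$. By (\ref{large}),
$f_v$ does not vanish identically on $Y$, so multiplication by $f_v$ is injective. Put
\[
U_v=\{\psi\in W_v:\ f_v\psi\in W_v\}.
\]
Then (\ref{slow}) gives
\[
\dim U_v=\dim(f_vW_v\cap W_v)\ge2(1-\beta_v)M-\tfrac32M=\big(\tfrac12-2\beta_v\big)M .
\]
For $\psi\in U_v$ we have $\deg_v(f_v\psi)\le3\sigma r$. Hence, by (\ref{large}),
\[
\deg_v\psi\le-3.9\,\sigma r .
\]
Complete a basis of $U_v$ to a basis $\psi_{v,1},\dots,\psi_{v,M}$ of $W$ by adding some of
the $\phi_\lambda$, $\lambda\in\cB$. As $m_v\ge0$,
\[
\sum_{l=1}^M\deg_v\psi_{v,l}\le\sum_{\lambda\in\cB}m_v(\lambda)
-3.9\,\sigma r\big(\tfrac12-2\beta_v\big)M .
\]
Averaging over $v$ and using (\ref{average}), we find
\begin{equation}\label{negative}
\sum_{v\in S'}w_v\sum_{l=1}^M\deg_v\psi_{v,l}
\le\Big(1-3.9\cdot\frac5{18}\Big)\sigma rM=-\frac{\sigma rM}{12}.
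\end{equation}
For $v\in S\setminus S'$ we take the $\phi_\lambda$, $\lambda\in\cB$, as the basis
$(\psi_{v,l})$. In this case $\log|\psi_{v,l}(\bP_i)|_v\le o(h_i)$ by (\ref{limit}).

\step{Step 6: conclusion.}
Put
\[
\mathbf x_i=(\phi_\lambda(\bP_i))_{\lambda\in\cB}\in\OS^M .
\]
Since $(\bP_i)$ is generic, $\mathbf x_i\ne0$ for large $i$. Moreover
$h(\mathbf x_i)=O(h_i)$. For each $v\in S$ there are independent linear forms
$L_{v,1},\dots,L_{v,M}$ over $\Kb$, not depending on $i$, with
$\psi_{v,l}(\bP_i)=L_{v,l}(\mathbf x_i)$. As $\rho_v=sw_v$, inequality (\ref{negative}) shows
that for large $i$
\[
\prod_{v\in S}\prod_{l=1}^M|L_{v,l}(\mathbf x_i)|_v\le\exp\Big(-\frac{s\sigma rM}{13}\,h_i\Big).
\]
So Theorem \ref{subspace} applies, and infinitely many $\mathbf x_i$ satisfy one non-trivial
linear equation. Thus a non-trivial combination of the $\phi_\lambda$, $\lambda\in\cB$,
vanishes at infinitely many $\bP_i$, and therefore on $Y$. This is impossible, because these
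functions form a basis of $W$. Hence (\ref{contra}) is false.\qed

\head{Proof of Corollary \ref{cor:torus}.} The hypothesis on $V$ means that no monomial
$x^\lambda$ with $\lambda\ne0$ is constant on $V$. Put $\kappa=120n^2$. We use induction on
$k=\dim V$. If $k=0$, then $N=0$.

Let $k\ge1$, let $Z$ be given by Theorem \ref{tool}, and put $e=\rk_VZ$. Then
\[
1\le N-\dim Z\le\kappa(k-e),
\]
so $e<k$. Take $L$ and $c$ as in Lemma \ref{ax}. A basis of $L$ defines a homomorphism
$\Gm^N\to\Gm^{\rank L}$. Let $V_1$ be the closure of the image of $V$. Its dimension is at most
$c\le e<k$, and no non-trivial monomial is constant on it. The $S$-unit points of degree at
most $n$ are dense in $V_1$, since they include the images of those of $V$. By induction,
$\rank L\le\kappa c$. Therefore
\[
\dim Z\le\kappa c+e-c\le\kappa e,
\]
and $N\le\kappa(k-e)+\kappa e=\kappa k$.\qed

\head{Proof of the Main Theorem \ref{main}.} Suppose that $\Sigma$ is a dense $S$-integral set
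of points of degree at most $n$. Choose units $u_1,\dots,u_N$ of $U$, independent modulo
constants, with $N>120n^2\dim U$. We enlarge $K$ so that they are defined over $K$. There is a
non-zero integer $a$ such that all the functions $au_j$ and $au_j^{-1}$ take values in $\OSb$
on $\Sigma$. We enlarge $S$ so that $a\in\OS^*$.

The morphism $(u_1,\dots,u_N):U\to\Gm^N$ now sends $\Sigma$ to a set of $S$-unit points of
degree at most $n$. This set is dense in the closure $V$ of the image of $U$. No non-trivial
monomial is constant on $V$, so Corollary \ref{cor:torus} gives
$N\le120n^2\dim V\le120n^2\dim U$, a contradiction.\qed

\head{Proof of Corollary \ref{cor:div}.} The principal divisors supported on
$D_1\cup\dots\cup D_q$ form a group of rank $q-r$. Hence the complement $U$ has
$u(U)=q-r>120n^2k$, and the Main Theorem applies. For $\PP^k$ we have $r=1$.\qed

\head{Proof of Corollary \ref{cor:plane}.} By Corollary \ref{cor:div}, the set lies in finitely
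many irreducible curves $C$, which we may take to be different from the $D_j$ and defined over
$K$. Let $b\ge0$ be the number of branches of $C$ at $O$. Each branch is tangent to at most one
$D_j$. For each of the remaining curves $D_j$, of which there are at least $q-b$, the
intersection number with $C$ at $O$ is
\[
{\rm mult}_OC\le\deg C<C\cdot D_j .
\]
So each of them meets $C$ at a point other than $O$, and such a point lies on at most two of
the $D_j$. The normalization of $C\setminus\bigcup D_j$ therefore has at least
$b+(q-b)/2\ge q/2>2n$ points at infinity. We conclude by Theorem \ref{curves}.\qed

\head{Proof of Corollary \ref{cor:cover}.} Suppose that $\Sigma\subset U_0(K)$ is $S$-integral
and dense. We may suppose that it lies in a dense open set over which the fibres of $\pi$ have
at most $n$ points. Then $\pi^{-1}(\Sigma)$ is dense in $U$ and consists of points of degree at
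most $n$.

Each $f\in\Kb[U]$ satisfies a monic equation with coefficients in $\Kb[U_0]$. Choose a non-zero
integer $a$ whose products with these coefficients take values in $\OSb$ on $\Sigma$. Then $af$
takes values in $\OSb$ on $\pi^{-1}(\Sigma)$. So $\pi^{-1}(\Sigma)$ is $S$-integral, which
contradicts the Main Theorem.\qed

\end{document}
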